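\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\St}{\mathrm{St}}

\begin{document}
\title[Finitely presented groups having large Tarski number]
{Finitely presented groups having\\ arbitrarily large Tarski number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over any field of positive characteristic we construct an infinite dimensional, finitely presented graded algebra in which, for every $m$, any $m$ elements of sufficiently high order generate a nilpotent subalgebra. From it we obtain, for every prime $p$ and every $m$, an infinite finitely presented $p$-group with property (T) whose $m$-generated subgroups are all finite. It follows that the Tarski numbers of finitely presented non-amenable groups are unbounded, even within one commensurability class.
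\end{abstract}
\maketitle

\section{Introduction}

A paradoxical decomposition shows that a group is too large to carry an invariant notion of size. It consists of disjoint subsets $P_1,\dots,P_k,Q_1,\dots,Q_l$ of a group $G$ and elements $g_i,h_j\in G$ such that
$$G=\bigcup_i g_iP_i=\bigcup_j h_jQ_j.$$
By Tarski's theorem, such a decomposition exists exactly when $G$ is non-amenable. The least possible value of $k+l$ is the \emph{Tarski number} $\T(G)$. Three increasingly strong conditions on a non-amenable group keep this number away from its minimum, which is $4$:
\begin{enumerate}
\item $G$ has no non-abelian free subgroup;
\item $G$ is a torsion group;
\item every $m$-generated subgroup of $G$ is finite, for a given $m\geq 2$.
\end{enumerate}
They give $\T(G)\geq 5$, $\T(G)\geq 6$ and $\T(G)\geq 2m+4$, respectively; see \cite{CGH,EGS}.

Infinite finitely generated groups satisfying (3) go back to Golod \cite{Gol}. Non-amenable ones exist, and this is how Ozawa's question whether Tarski numbers are unbounded was answered. Indeed, Ershov, Golan and Sapir \cite{EGS} describe one finitely generated non-amenable group whose subgroups of finite index have unbounded Tarski numbers. These constructions impose a new set of relations for each $m$-tuple of elements, so they leave the question open for finitely presented groups. The classical finitely presented non-amenable groups satisfying (1) do not help. The groups of Ol'shanskii and Sapir \cite{OS} contain free Burnside groups, and so have Tarski number at most $14$ by \cite{CGH}. Those of Lodha and Moore \cite{LM} have Tarski number at most $25$ \cite{Lod}.

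We settle the question by constructing a finitely presented non-amenable group which, for every $m$, has a subgroup of finite index satisfying (3) (Theorem \ref{main}). The main step is a finitely presented version of Golod's algebra (Theorem \ref{golod}).

The question is related to the study of Unbounded Generating Number (UGN) by Abrams, Nam and Phuc \cite{ANP}. There, following Ara, a ring $R$ is seen to lack UGN exactly when some multiple $u$ of the order-unit $[R]$ satisfies $2u\leq u$, and this makes UGN a Morita invariant. A group is non-amenable exactly when its translation ring lacks UGN \cite{Ele,LO}. Its Tarski number measures the size of a witness to $2u\leq u$, and passing to a subgroup of finite index is a Morita equivalence. Our method has a loose parallel in \cite{ANP}. A question about a ring is moved to a monoid defined by substitution rules, the rules are controlled by a confluence lemma, and the answer is carried along a chain of changes of presentation. Here the chain is infinite.

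Several ideas are borrowed. Systems which simulate themselves are due to G\'acs \cite{Gac} and to Durand, Romashchenko and Shen \cite{DRS}. The way we keep a deterministic computation sound when its steps may be reversed is that of \cite{LP}. Counting the factors of long products, and killing them on aligned blocks, comes from Golod and from Lenagan and Smoktunowicz \cite{LS}. An infinite finitely presented nil semigroup was constructed by Ivanov-Pogodaev and Kanel-Belov \cite{IK}.

The closest earlier work is, as we recall it, the 2026 announcement by OpenAI \cite{OAI} of a finitely presented nil algebra and an infinite finitely presented torsion group. The latter is a Steinberg group over an algebra encoding a hierarchy of simulations. We cite this from memory and use no result from it, but we claim no novelty for that general plan or for the case $m=1$. The point here is to handle $m\geq2$, where exponentially many products must vanish at once.

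The paper proceeds as follows. Section \ref{sec:tower} defines a sequence of finitely presented monoids, each simulating the next, and proves the confluence lemma (Lemma \ref{confluence}). Section \ref{sec:golod} shows that the algebra of the first monoid is infinite dimensional (Proposition \ref{infinite}) and has Golod's property. Section \ref{sec:groups} passes to groups. We first fix some notation.

Throughout, $K$ is a field of characteristic $p>0$, and logarithms are to base $2$. For a finite set $\Lambda$, we write $\Lambda^n$ for the set of words of length $n$ and $K\Lambda^n$ for its span in the free algebra $K\langle\Lambda\rangle$.

A \emph{rule} on $\Lambda$ is a map $f:\Lambda^2\to\Lambda^2\cup\{0\}$. A \emph{move} replaces a word $x\alpha\beta x'$ by $xf(\alpha\beta)x'$, which is a word or $0$. A finite set of rules presents a monoid with zero. The \emph{algebra} of the rules is the quotient of $K\langle\Lambda\rangle$ by the relations $\alpha\beta=f(\alpha\beta)$. It is graded by length, and its defining ideal is spanned by the differences $u-u'$, where $u'$ results from the word $u$ by one move.

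For words $x,x'$, let $\xi\mapsto x^{-1}\xi x'^{-1}$ be the linear map which sends $xux'$ to $u$ and every other word to $0$. Its values at $\xi$ are the \emph{slices} of $\xi$.

\section{Monoids having a tower of simulations}\label{sec:tower}

In this section we define, for each level $k\geq0$, an alphabet $\Lambda_k$ and three rules on it. Sixteen letters of level $k$ will store one letter of level $k+1$. Two of the rules simulate the next level. The third acts only at certain sparse levels and places, where it makes the contents of neighboring letters commute. We begin by specifying those levels and places.

\begin{defn}\label{schedule}
Set
$$j_1=1,\qquad q_i=j_i+16^{j_i}/8,\qquad j_{i+1}=q_i+i,\qquad s_i=16^{q_i-j_i}=2^{16^{j_i}/2}.$$
The $j_i$ are the \emph{exchange levels}. For $1\leq a\leq16$ and $y\in\{0,1\}$, let
$$\zeta_k(a,y)=\begin{cases}
0&\text{if }k=0,\\
y&\text{if }j_i\leq k<q_i,\\
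y\,\delta_{a,1}&\text{if }q_i\leq k<j_{i+1}-1,\\
\delta_{a,1}&\text{if }k=j_{i+1}-1.
\end{cases}$$
For $z\in\{0,1\}$ define subsets $\Phi_k(z)\subseteq\Phi_k^+(z)$ of $\{1,\dots,16^k\}$ recursively, starting from $\Phi_0(z)=\emptyset$. The set $\Phi^+_k(z)$ is everything if $k$ is an exchange level and $z=1$, and is $\Phi_k(z)$ otherwise. For $1\leq h\leq 16^k$,
$$(a-1)16^k+h\in\Phi_{k+1}(y)\iff h\in\Phi_k^+(\zeta_k(a,y)).$$
The positions in $\Phi_k(z)$ are called \emph{frozen}. \hfill$\Box$
\end{defn}

\begin{rem}\label{tree}
Let $j=j_n$. Consider the ordered $16$-ary tree with root at level $j$ and leaves at level $0$. Label the root $0$ or $1$. If a vertex of level $k+1$ has label $y$, give its $a$th child the label $\zeta_k(a,y)$. The labels below the root do not depend on that of the root.

For $i<n$, the vertices of level $j_i$ labelled $1$ are the first $s_i$ descendants of each vertex of level $j_{i+1}$. So they form maximal runs of length $s_i$, and they make up the fraction $16^{-i}$ of their level. The set $\Phi_j:=\Phi_j(0)=\Phi_j(1)$ consists of the leaves lying below such a run for some $i<n$. Hence $|\Phi_j|\leq16^j/15$. \hfill$\Box$
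\end{rem}

By a \emph{machine} we mean a deterministic Turing machine with two writable binary tapes of fixed finite length, the \emph{main tape} and the \emph{work tape}. It has two halting states, accepting and rejecting. We identify a machine with a binary string $e$ listing its instructions.

The next definitions depend on a machine $e$ and an integer $w$, which will be chosen in Lemma \ref{fixedpoint}. Put $w_k=2^kw$ and
$$\Lambda_k=\{0,1\}\times\{0,1\}^{8w_k}\times\{0,1\}^{16^k}.$$
The three components of a letter are its \emph{flag} $z$, its \emph{control} and its \emph{load}. The letter is \emph{flagged} if $z=1$. Its \emph{frozen bits} are the bits of the load at the positions in $\Phi_k(z)$. At an exchange level, the rest of the load is the \emph{token} of the letter. A pair of letters consists of $N_k=2(1+8w_k+16^k)$ bits.

\begin{defn}\label{letters}
A \emph{memory} $\mu$ of level $k$ has five entries: a state of $e$, a main tape position in $\{1,\dots,N_{k+1}\}$, a work tape of $w_k$ bits, a position on that tape, and a clock value in $\{0,\dots,2^{w_k}-1\}$.

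A \emph{status} is one of the symbols in the table below, where $\mu$ is a memory and $\nu\in\{1,2,3\}$. Each status has a left and a right \emph{port}, with the convention $(0,\sL)=(32,\sR)=*$.
$$\begin{array}{l|c|c|c}
\text{status}&\text{index}&\text{left port}&\text{right port}\\ \hline
\circ\ \text{(idle)}& &*&*\\
\sL_h&1\leq h\leq31&(h-1,\sL)&(h,\sL)\\
\sR_h&2\leq h\leq32&(h-1,\sR)&(h,\sR)\\
\sC_h(\mu)\ \text{(computing head)}&1\leq h\leq32&(h-1,\sL)&(h,\sR)\\
\sW_h(\nu)\ \text{(withdrawing head)}&1\leq h\leq32&(h-1,\sL)&*
\end{array}$$
Divide the control into eight fields of $w_k$ bits. The first records an \emph{address} $a\in\{1,\dots,16\}$ and a bit $y$. The second records the kind of status, with $h$ and $\nu$. The next five record $\mu$. Numbers are written in binary and unused bits are zero. The eighth field is arbitrary, and is called the \emph{data}.

A letter is \emph{valid} if its first seven fields form such a record, $z=\zeta_k(a,y)$, and $h\equiv a\pmod{16}$ whenever the status is not idle. \hfill$\Box$
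\end{defn}

Let $\langle e,w,k,\nu\rangle$ be a self-delimiting binary code for this quadruple, of length $O(|e|+\log w+\log(k+2))$. We always take $w$ so large that, for every $k$, the entries above fit in their fields and $\langle e,w,k+1,\nu\rangle$ fits in $w_k$ bits. This is possible because $\log N_{k+1}=O(k+\log w)$.

\begin{defn}\label{legal}
A word is \emph{legal} if its letters are valid and, for any consecutive letters $\alpha\beta$,
\begin{enumerate}
\item the address of $\beta$ is that of $\alpha$ plus one, modulo $16$;
\item $\alpha$ and $\beta$ have the same bit $y$, unless $\alpha$ has address $16$;
\item the right port of $\alpha$ equals the left port of $\beta$.
\end{enumerate}
A \emph{block} is a legal word with addresses $1,\dots,16$. It \emph{carries} the letter of $\Lambda_{k+1}$ whose flag is $y$, whose control is the concatenation of the sixteen data fields, and whose load is the concatenation of the sixteen loads. (Note that $16w_k=8w_{k+1}$.) Each $\alpha\in\Lambda_{k+1}$ is carried by exactly one block $E(\alpha)$ of idle letters. Extend $E$ to a homomorphism $K\langle\Lambda_{k+1}\rangle\to K\langle\Lambda_k\rangle$.

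A \emph{cut} in a legal word is a place which precedes a letter with address $1$ and left port $*$, or follows a letter with address $16$ and right port $*$. A legal word is \emph{closed} if it is empty or both of its ends are cuts. A \emph{segment} is a nonempty closed word with no other cuts. \hfill$\Box$
\end{defn}

A product of closed words is closed, and a closed word is uniquely a product of segments. By the table, the letters of a closed word which are not idle form disjoint intervals of the two kinds
$$\sL_1\cdots\sL_{h-1}\sW_h(\nu),\qquad \sL_1\cdots\sL_{h-1}\sC_h(\mu)\sR_{h+1}\cdots\sR_{32}.$$
We call these intervals \emph{sessions}. Each session starts at the first letter of a block, so no block meets two sessions.

\begin{lem}\label{cuts}
At least one end of every block is a cut. In particular, a segment consists of one or two blocks.
\end{lem}
\begin{proof}
If the right end is not a cut, then the last letter has index $16$. Following the ports to the left, we find that the first letter has index $1$. Its left port is therefore $*$.
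\end{proof}

A session with a computing head covers two blocks. We regard the pair of letters which they carry as a main tape of $N_{k+1}$ bits. Each of these bits is \emph{held} by one of the $32$ letters, a flag being held by the first letter of its block.

Access to this tape is restricted in two ways. The two flags can be read but are never changed. A frozen bit is read as $0$ and is never changed. By Definition \ref{schedule}, the frozen bits of the tape held by a letter with flag $z$ are those at the positions $\Phi_k^+(z)$ of its load. So both restrictions can be recognized from the holding letter alone.

\begin{defn}\label{rules}
Every session has exactly one \emph{next step}, as follows.
\begin{enumerate}
\item[(a)] A withdrawing head performs $\sL_{h-1}\sW_h(\nu)\to\sW_{h-1}(\nu)\,\circ$ if $h>1$, and $\sW_1(\nu)\to\circ$ if $h=1$.
\item[(b)] For a head $\sC_h(\mu)$, let $h'=32$ if the state in $\mu$ is halting. Otherwise let $h'$ be the index of the letter holding the scanned bit. If $h\neq h'$, the head goes one place towards $h'$, by $\sC_h(\mu)\sR_{h+1}\to\sL_h\sC_{h+1}(\mu)$ or $\sL_{h-1}\sC_h(\mu)\to\sC_{h-1}(\mu)\sR_h$.
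\item[(c)] Suppose $h=h'$. An accepting head becomes $\sW_{32}(1)$, and a rejecting head gives $0$. Otherwise one instruction of $e$ is executed, and the clock increases by one. The result is $0$ if a tape position or the clock leaves its range.
\end{enumerate}
A step involving only the head is assigned to the pair formed with its right neighbor if $h<32$, and with its left neighbor if $h=32$. Thus a legal pair has at most one step assigned to it, and this step depends only on the pair. The rules of level $k$ are these.
\begin{enumerate}
\item[$f_1$:] An illegal pair goes to $0$. A legal pair performs its assigned step, if it has one.
\item[$f_2$:] In a legal pair with statuses $\sL_{31}\sW_{32}(\nu)$, the second status becomes $\sC_{32}(\mu_\nu)$. The memory $\mu_\nu$ has the initial state, both positions $1$, clock $0$, and work tape $\langle e,w,k+1,\nu\rangle$ padded with zeros.
\item[$f_3$:] If $k$ is an exchange level, a legal pair of flagged letters exchanges its two tokens when they differ, and goes to $0$ when they are equal.
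\end{enumerate}
In all other cases the pair is unchanged. Let $B_k$ be the algebra of these rules. \hfill$\Box$
\end{defn}

\begin{rem}\label{invariants}
(1) If a rule changes a pair into a different pair, then both are legal. They have the same flags, addresses and bits $y$, and the same two outer ports. Hence, if a move turns a word $u$ into a word $u'$, then $u$ is closed if and only if $u'$ is closed.

(2) The rules neither depend on nor change frozen bits. So flipping a given frozen bit, in all words with a given sequence of flags, commutes with all moves. It follows that whether a word vanishes in $B_k$ does not depend on its frozen bits. \hfill$\Box$
\end{rem}

We now choose the machine so that it computes the very rules which refer to it.

\begin{lem}\label{fixedpoint}
There are $e$ and $w$ with the following property. Let $k\geq0$, $\nu\in\{1,2,3\}$ and $\alpha\beta\in\Lambda_{k+1}^2$. Start $e$ with $\alpha\beta$ on the main tape and $\langle e,w,k+1,\nu\rangle$ on a work tape of $w_k$ bits. Then $e$ halts in fewer than $2^{w_k}$ steps, without leaving its tapes or ever changing a flag or a frozen bit. It rejects if $f_\nu(\alpha\beta)=0$. Otherwise it accepts, leaving $f_\nu(\alpha\beta)$ on the main tape.
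\end{lem}
\begin{proof}
First let $e$ be arbitrary. We describe a single machine $U$ which, given $\langle e,w,k,\nu\rangle$ on its work tape, applies the rule $f_\nu$ of level $k$ for the parameters $e,w$ to its main tape.

In a valid letter, the address, index, state and two tape positions have $O(|e|+\log N_k)$ significant bits. So $U$ can check their ranges and copy them to its work tape. It computes $\zeta_k$ from Definition \ref{schedule}. It decides membership in $\Phi_k(z)$ or $\Phi_k^+(z)$ by descending through the base $16$ digits of the position. For this it needs only those $j_i$ which are at most $k$, and the corresponding $q_i$ and $j_{i+1}$, one $i$ at a time. These numbers have $O(k+1)$ bits. Thus $U$ can decide which clause of Definition \ref{rules} applies, looking up one instruction of $e$ if necessary.

The long strings involved are the memory fields and the tokens. They need only be compared, copied, cleared, exchanged, incremented, or altered at specified positions. All of this can be done bit by bit on the main tape, with a bounded number of pointers, and without changing flags or frozen bits. Hence there is an absolute constant $c$ such that $U$ uses at most $c(|e|+\log N_k)$ work cells and at most $(|e|+N_k)^c$ steps.

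The instructions of $U$ do not depend on $e$ or $w$, so we may take $e=U$. Since $\log N_{k+1}=O(k+\log w)$, for large $w$ we have
$$c(|e|+\log N_{k+1})\leq 2^kw\quad\text{and}\quad(|e|+N_{k+1})^c<2^{2^kw}$$
for all $k\geq0$ simultaneously.
\end{proof}

These values of $e$ and $w$ are fixed from now on.

\begin{lem}[Confluence]\label{confluence}
Let $u$ be a closed word of level $k$. Performing next steps for as long as possible leads, in finitely many moves, to a result which does not depend on their order. This result is $E(D(u))$, where $D(u)$ is $0$ or a word of level $k+1$. Moreover:
\begin{enumerate}
\item $u=E(D(u))$ in $B_k$, and $D(uv)=D(u)D(v)$ for closed words $u,v$;
\item if a move of $f_1$ or $f_2$ turns $u$ into a word $u'$, then $D(u)=D(u')$ in $B_{k+1}$;
\item $E$ induces a homomorphism $B_{k+1}\to B_k$.
\end{enumerate}
\end{lem}
\begin{proof}
Different sessions lie in different blocks, and each evolves deterministically within its own blocks. A computing head makes at most $31$ steps of type (b) before a step of type (c), and the clock bounds the number of steps of type (c). A withdrawing head disappears within $32$ steps. This proves the first assertion, statement (1), and statement (2) for $f_1$.

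Suppose $f_2$ acts on a session $\sL_1\cdots\sL_{31}\sW_{32}(\nu)$ whose blocks carry $\alpha\beta$. Before the move, the session ends in $E(\alpha\beta)$. After the move, it runs $e$ on the pair $\alpha\beta$ with its frozen bits read as $0$. By Lemma \ref{fixedpoint} and Remark \ref{invariants}(2), it then ends in $E(f_\nu(\alpha\beta))$. The other sessions are unaffected, so (2) holds for $f_2$.

Such a session can be placed on the two blocks $E(\alpha\beta)$ for any $\alpha,\beta$ and $\nu$. By (1), this gives $E(\alpha\beta)=E(f_\nu(\alpha\beta))$ in $B_k$, which is (3).
\end{proof}

\section{Finitely presented algebras having Golod's property}\label{sec:golod}

Here we study the finitely presented graded algebra $A:=B_0=\bigoplus_{n\geq0}A_n$, where $A_0=K$. Write $A_{\geq t}=\bigoplus_{n\geq t}A_n$. We first show that the relations do not collapse $A$.

Call a word of level $k$ \emph{separated} if either $k$ is not an exchange level, or the tokens within each run of flagged letters are pairwise distinct.

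\begin{lem}\label{nonzero}
If a word $v$ is nonzero in $B_{k+1}$ and $E(v)$ is separated, then $E(v)$ is nonzero in $B_k$.
\end{lem}
\begin{proof}
Let $\mathcal W$ be the set of closed separated words $u$ of level $k$ with $D(u)\neq0$ in $B_{k+1}$. It contains $E(v)$. We claim that, if a move turns a word $u$ into $u'$, then $u\in\mathcal W$ if and only if $u'\in\mathcal W$.

Suppose $u'=0$. Then $u$ has an illegal pair, or a next step giving $0$, or two adjacent flagged letters with equal tokens. In each case $u\notin\mathcal W$.

Suppose $u'$ is a word. By Remark \ref{invariants}(1), we may assume that both words are closed. At an exchange level, $f_1$ and $f_2$ do not change the load of a flagged letter, and $f_3$ permutes the tokens within a run. So $u$ is separated exactly when $u'$ is. For $f_1$ and $f_2$ the claim now follows from Lemma \ref{confluence}(2). A move of $f_3$ changes only bits which are frozen in the carried letters, and no session reads or writes these. Hence $D(u)$ and $D(u')$ are both $0$, or they differ only in frozen bits. The claim follows from Remark \ref{invariants}(2).

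Consequently the linear functional which is $1$ on the words of $\mathcal W$, and $0$ on all other words, vanishes on the defining ideal of $B_k$. It does not vanish on $E(v)$.
\end{proof}

\begin{prop}\label{infinite}
The algebra $A$ is infinite dimensional.
\end{prop}
\begin{proof}
Let $j=j_n$, let $v_j$ be a letter of level $j$, and put $v_k=E(v_{k+1})$ for $0\leq k<j$. The flags of these words are the labels of Remark \ref{tree}. For each $k$, the loads of $v_k$ concatenate to the load of $v_j$.

The tokens of the flagged letters of the words $v_{j_i}$, $i<n$, occupy pairwise disjoint sets of positions in that load. Indeed, a position used at one exchange level is frozen at all higher ones. A token of level $j_i$ has at least $\frac{14}{15}16^{j_i}$ bits, so it has at least $s_i$ possible values. The runs at that level have length $s_i$. We can therefore choose the load of $v_j$ so that every $v_k$ is separated.

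The letter $v_j$ is nonzero in $B_j$, because the relations have degree $2$. By Lemma \ref{nonzero}, the word $v_0$, of length $16^{j}$, is nonzero in $A$. Since $n$ is arbitrary, the result follows.
\end{proof}

In the other direction, no long nonzero word can avoid the rule $f_3$. By Lemma \ref{cuts}, a legal word of length at least $64$ has the form
\begin{equation}\label{core}
xux',\qquad |x|,|x'|<32,
\end{equation}
where the closed word $u$ extends from the first cut to the last.

\begin{lem}\label{runs}
For each $i$, every sufficiently long word which is nonzero in $B_{j_i}$ contains $s_i$ consecutive flagged letters.
\end{lem}
\begin{proof}
A long word which is nonzero in $B_k$ is legal, so it has the form \eqref{core}. Then $u\neq0$ in $B_k$. By Lemma \ref{confluence}, $D(u)$ is a long word which is nonzero in $B_{k+1}$. If a letter of $D(u)$ has flag $y$, then the corresponding block of $u$ has flags $\zeta_k(1,y),\dots,\zeta_k(16,y)$.

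Now use downward induction on $k$. For $k=j_{i+1}-1$, every block contains a flagged letter. Hence every sufficiently long nonzero word contains a flagged letter when $q_i\leq k<j_{i+1}$. It follows that every sufficiently long nonzero word contains $16^{q_i-k}$ consecutive flagged letters when $j_i\leq k\leq q_i$.
\end{proof}

The next example shows how such a run kills sums of words while sparing individual words.

\begin{example}\label{frobenius}
Let $\Theta$ be the set of possible tokens at an exchange level $j$. Fix a legal word of level $j$ containing a run of $s$ flagged letters, and let only the tokens in this run vary. We obtain a linear map $K\Theta^s\to B_j$. By the rule $f_3$, it factors through the commutative algebra
$$C=K[\Theta]/(\theta^2\mid\theta\in\Theta).$$
A product of distinct tokens is nonzero in $C$. However, every $\tau\in C$ without constant term satisfies $\tau^p=0$, because the $p$th power map is additive. For instance, if $p=2$ and $\theta\neq\theta'$, then $(\theta+\theta')^2=0$ although $\theta\theta'\neq0$. \hfill$\Box$
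\end{example}

\begin{defn}
A \emph{factorial family} of level $k$ is a sequence $Z$ of subspaces $Z_n\subseteq K\Lambda_k^n$, $n\geq0$, whose sum is closed under slices. This implies that $Z_{n+n'}\subseteq Z_nZ_{n'}$, where a product of subspaces means the span of the products. The family is \emph{null} if $Z_n$ vanishes in $B_k$ for all large $n$.

Extend $D$ to a linear map $K\langle\Lambda_k\rangle\to K\langle\Lambda_{k+1}\rangle$ by sending the words which are not closed to $0$. Let $Z'$ be the factorial family of level $k+1$ spanned by the slices of the elements of $D(Z_{16N})$, for all $N\geq0$. \hfill$\Box$
\end{defn}

\begin{lem}\label{transfer}
Let $Z$ be a factorial family of level $k$.
\begin{enumerate}
\item If $D(Z_{16N})$ vanishes in $B_{k+1}$ for all large $N$, then $Z$ is null. In particular, $Z$ is null whenever $Z'$ is null.
\item For $n\geq1$ we have $\dim Z'_n\leq\bigl(1+|\Lambda_k|^{16}|\Lambda_{k+1}|\bigr)^2\dim Z_{16n}$.
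\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $\xi\in Z_n$, with $n$ large. Illegal words vanish in $B_k$. Group the legal words of length $n$ according to the pair $(x,x')$ in \eqref{core}. Each group consists of all the words $xux'$ with $u$ closed and of the appropriate length. By Lemma \ref{confluence}(1),
$$\xi=\sum_{(x,x')}x\,E\bigl(D(x^{-1}\xi x'^{-1})\bigr)\,x'\quad\text{in }B_k.$$
Each slice here lies in $Z_{16N}$ for some $N$ with $16N>n-64$. So every term vanishes, by the hypothesis and Lemma \ref{confluence}(3).

(2) Fix a window of $n$ consecutive places among $N$, and the corresponding window of $16n$ places among $16N$. An element of $Z_{16N}$ is a sum of terms $v\xi v'$, where $v,v'$ are words and $\xi\in Z_{16n}$ occupies the window.

Suppose $D(v\xi v')\neq0$. By Lemma \ref{cuts}, we can write $v=v_0x$ and $v'=x'v_0'$, where $v_0,v_0'$ are closed and each of $x,x'$ is empty or a block. Then
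$$D(v\xi v')=D(v_0)\,D(x\xi x')\,D(v_0').$$
Every slice of this element at the chosen window is therefore a scalar multiple of some $\alpha^{-1}D(x\xi x')\alpha'^{-1}$. Here $\alpha$ is empty if $x$ is empty, and is a letter of $\Lambda_{k+1}$ otherwise; likewise for $\alpha'$. There are at most $1+|\Lambda_k|^{16}|\Lambda_{k+1}|$ choices for each of $(x,\alpha)$ and $(x',\alpha')$. For each choice we obtain a linear image of $Z_{16n}$.
\end{proof}

Golod's property will follow from the next result.

\begin{thm}\label{null}
Every factorial family $Z$ of level $0$ with $\dim Z_n=O(2^{n/32})$ is null.
\end{thm}
\begin{proof}
Put $Z^{(0)}=Z$ and $Z^{(k+1)}=(Z^{(k)})'$. Let $j=j_i$, $\ell=16^j$ and $X=Z^{(j-1)}$. The implied constants below do not depend on $i$.

Since $\log|\Lambda_k|=16^k+O(2^k)$, the factor in Lemma \ref{transfer}(2) has logarithm $4\cdot16^{k+1}+O(2^k)$. Summing over $k\leq j-2$, we find
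\begin{equation}\label{bound1}
\dim X_{16}+\dim X_{32}\leq 2^{4\ell/15+O(2^j)}(\dim Z_\ell+\dim Z_{2\ell})\leq2^{4\ell/15+\ell/16+O(2^j)}.
\end{equation}

For $n=1,2$, project $X_{16n}$ onto the span of the segments by deleting all other words, and apply $D$. Call the resulting space $Y_n\subseteq K\Lambda_j^n$. We have $X_{16N}\subseteq X_{16n_1}\cdots X_{16n_r}$ whenever $n_1+\dots+n_r=N$. Sorting closed words by the lengths of their segments therefore gives
\begin{equation}\label{product}
D(X_{16N})\subseteq\sum Y_{n_1}\cdots Y_{n_r},
\end{equation}
where the sum is over all sequences of $1$'s and $2$'s with sum $N$.

Write a letter of level $j$ as a token in $\Theta$ together with a \emph{frame}, which consists of its flag, its control and its frozen bits. By Remark \ref{tree}, there are at most $2^{\ell/15+O(2^j)}$ frames. Each element of $Y_n$ is a sum, over the words of $n$ frames, of that word tensored with a coefficient in $K\Theta^n$. Let $T_n\subseteq K\Theta^n$ be the span of all these coefficients. Let $\mathcal B$ be the union of a basis of $T_1$ and a basis of $T_2$. By \eqref{bound1},
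$$|\mathcal B|\leq2^{2\ell/15+4\ell/15+\ell/16+O(2^j)}=2^{37\ell/80+O(2^j)}.$$
Now $s_i=2^{\ell/2}$ and $2^j=\ell^{1/4}$. So we can fix $i$ with
\begin{equation}\label{pigeon}
s_i/2-1>(p-1)|\mathcal B|.
\end{equation}

Let $N$ be large. By \eqref{product}, every element of $D(X_{16N})$ is a linear combination of terms which have a fixed word of frames and a token part $\tau_1\otimes\dots\otimes\tau_r$, with each $\tau_h\in\mathcal B$. We show that each such term vanishes in $B_j$.

Legality and flags depend only on the frames. So, by Lemma \ref{runs}, we may assume that the frames are those of a legal word containing $s_i$ consecutive flagged letters. At least $s_i/2-1$ of the factors $\tau_h$ lie wholly within this run. By \eqref{pigeon}, some $p$ of these factors are equal to the same $\tau\in\mathcal B$. Expand all the other factors into words. In each resulting summand, the tokens in the run define a multiple of $\tau^p=0$ in the algebra $C$ of Example \ref{frobenius}. Hence the term vanishes.

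By Lemma \ref{transfer}(1), the family $X=Z^{(j-1)}$ is null. Repeated use of the same statement shows that $Z$ is null.
\end{proof}

\begin{thm}\label{golod}
Over any field of positive characteristic, the finitely presented graded algebra $A$ is infinite dimensional. If $1\leq m<2^{t/32}$, then any $m$ elements of $A_{\geq t}$ generate a nilpotent non-unital subalgebra. In particular, $A_{\geq1}$ is nil.
\end{thm}
\begin{proof}
The first statement is Proposition \ref{infinite}. Lift the $m$ elements to $b_1,\dots,b_m\in K\langle\Lambda_0\rangle$, involving only words whose lengths lie between $t$ and some $t'$. Let $Z$ be the factorial family spanned by the slices of the homogeneous components of all products of the $b_h$.

Consider such a component and a window of length $n$ in it. Expand the product by choosing one word from each factor. Group the terms according to which factors lie wholly within the window, and according to the words chosen from all the other factors. The slice of each group is a scalar multiple of $x\xi x'$. Here $x,x'$ are words of length less than $t'$, and $\xi$ is the component of degree $n-|x|-|x'|$ of a product of at most $n/t$ of the $b_h$. Thus
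$$\dim Z_n=O\bigl((n+1)m^{n/t}\bigr)=O(2^{n/32}).$$
By Theorem \ref{null}, there is an $n_0$ such that $Z_n$ vanishes in $A$ for all $n\geq n_0$. Every homogeneous component of a product of $n_0$ of the $b_h$ lies in such a $Z_n$. So all these products vanish in $A$. The last statement is the case $m=t=1$.
\end{proof}

\begin{cor}
We have $\dim A_n\geq2^{n/32}$ for all $n$. Thus a finitely presented graded algebra of exponential growth can have a nil augmentation ideal.
\end{cor}
\begin{proof}
Consider the words which are not, in $A$, linear combinations of lexicographically smaller words of the same length. They form a basis of $A$, and every factor of such a word is again such a word. So they span a factorial family $Z$ with $\dim Z_n=\dim A_n$, and this family is not null. If the inequality failed for one $n$, submultiplicativity would give $\dim Z_n=O(2^{n/32})$, contrary to Theorem \ref{null}.
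\end{proof}

\section{Finitely presented groups having large Tarski number}\label{sec:groups}

In this last section we turn the algebra $A$ into a group. We first recall why finite subgroups force a large Tarski number.

The \emph{translation ring} $R(G)$ is the ring of operators on the vector space $KG$ spanned by the maps $x\mapsto\varphi(x)\,gx$ $(x\in G)$, where $g\in G$ and $\varphi:G\to K$ is any function. The following bound is known \cite{EGS}. We prove it in the language of \cite{ANP}.

\begin{lem}\label{lower}
If $G$ is non-amenable and all its $m$-generated subgroups are finite, then $\T(G)\geq2m+4$.
\end{lem}
\begin{proof}
Take a paradoxical decomposition with $k+l$ pieces, written as in the Introduction. Replacing each $g_i$ by $g_1^{-1}g_i$, we may assume that $g_1=1$. Let $b_1\in R(G)$ send $x\in G$ to $g_i^{-1}x$, where $i$ is least with $x\in g_iP_i$. Define $b_2$ in the same way from the $h_j$ and $Q_j$. These are injections of $G$ with disjoint images, so their transposes $a_1,a_2$ satisfy $a_ib_j=\delta_{ij}$. Thus they witness $2[R(G)]\leq[R(G)]$.

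Suppose $k\leq m+1$. Then $H=\langle g_2,\dots,g_k\rangle$ is finite, and $b_1$ maps each finite set $Hx$ injectively into itself. So $b_1$ is invertible. Now $a_2b_1=0$ gives $a_2=0$, contradicting $a_2b_2=1$. Hence $k\geq m+2$, and by symmetry $l\geq m+2$.
\end{proof}

For a unital ring $R$ and $n\geq3$, the \emph{Steinberg group} $\St_n(R)$ has generators $x_{ij}(a)$, for $1\leq i\neq j\leq n$ and $a\in R$. Its relations are
\begin{gather*}
x_{ij}(a)x_{ij}(b)=x_{ij}(a+b),\qquad [x_{ij}(a),x_{jk}(b)]=x_{ik}(ab)\quad(i\neq k),\\
[x_{ij}(a),x_{kl}(b)]=1\quad(i\neq l,\ j\neq k).
\end{gather*}
It maps to $GL_n(R)$ by sending the generators to elementary matrices. The kernel is denoted by $K_2(n,R)$. We use four published results, none of which requires $R$ to be commutative.
\begin{enumerate}
\item[(A)] If $R$ is a finitely presented ring and $n\geq4$, then $\St_n(R)$ is finitely presented (Krsti\'c and McCool \cite{KM}).
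\item[(B)] If $R$ is finitely generated and $n\geq3$, then $\St_n(R)$ has Kazhdan's property (T) (Ershov and Jaikin-Zapirain \cite{EJ}).
\item[(C)] If $n\geq\mathrm{sr}(R)+2$, where $\mathrm{sr}$ is the Bass stable rank, then $K_2(n,R)\to K_2(R)$ is injective (van der Kallen \cite{vdK}). Also, $K_2(R)$ is the center of the stable Steinberg group, and $K_2(\mathbb F_p)=0$ \cite{Mil}.
\item[(D)] If $pR=0$, then the kernel $NK_2(R)$ of the map $K_2(R[X])\to K_2(R)$ induced by $X\mapsto0$ is a $p$-primary torsion group (Weibel \cite{Wei}).
\end{enumerate}
From now on $K=\mathbb F_p$.

\begin{lem}\label{kernel}
The group $K_2(5,A)$ is central in $\St_5(A)$ and is $p$-primary torsion.
\end{lem}
\begin{proof}
Since $A_{\geq1}$ is nil, the ring $A$ is local, and so has stable rank one. By (C), $K_2(5,A)$ embeds in $K_2(A)$. A commutator of an element of $K_2(5,A)$ with an element of $\St_5(A)$ lies in $K_2(5,A)$ and has trivial image in $K_2(A)$. It is therefore trivial.

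Let $\psi:A\to A[X]$ be the ring homomorphism with $\psi(a)=aX^n$ for $a\in A_n$. Its composite with $X\mapsto1$ is the identity, so $\psi$ is injective on $K_2$. Its composite with $X\mapsto0$ factors through $\mathbb F_p$, so $\psi$ maps $K_2(A)$ into $NK_2(A)$. Now apply (D).
\end{proof}

We can now prove the main result.

\begin{thm}\label{main}
Let $p$ be a prime and let $G=\St_5(A)$. For $t\geq1$, let $G_t$ be the kernel of $G\to GL_5(A/A_{\geq t})$. Then $G_t$ has finite index in $G$, and is an infinite, finitely presented $p$-group with property \textup{(T)}. If $1\leq m<2^{t/32}/25$, then every $m$-generated subgroup of $G_t$ is finite, and
$$2m+4\leq\T(G_t)<\infty.$$
In particular, the Tarski numbers of finitely presented non-amenable groups are unbounded.
\end{thm}
\begin{proof}
The ring $A$ is finitely presented, so $G$ is finitely presented and has property (T), by (A) and (B). The elements $x_{12}(a)$, $a\in A$, have distinct images in $GL_5(A)$. Hence $G$ is infinite by Proposition \ref{infinite}. The ring $A/A_{\geq t}$ is finite, so $G_t$ has finite index and inherits these three properties. An infinite discrete group with property (T) is non-amenable, so $\T(G_t)<\infty$.

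Let $H\leq G_t$ be generated by $m$ elements, where $25m<2^{t/32}$. Their images in $GL_5(A)$ have the form $1+M_1,\dots,1+M_m$, where the $25m$ entries of the $M_h$ lie in $A_{\geq t}$. By Theorem \ref{golod}, these entries generate a nilpotent subalgebra $J$. Being finitely generated and nilpotent, $J$ is finite. So the image of $H$ lies in the finite $p$-group $1+M_5(J)$.

The kernel $H\cap K_2(5,A)$ has finite index in $H$, and hence is finitely generated. By Lemma \ref{kernel}, it is a finite $p$-group. Therefore $H$ is a finite $p$-group, and Lemma \ref{lower} gives the lower bound.

Finally, $G_{t'}$ is a $p$-group for large $t'$, by the case $m=1$. The quotient $G_1/G_{t'}$ embeds in the finite $p$-group $1+M_5(A_{\geq1}/A_{\geq t'})$. So $G_1$ is a $p$-group, and hence so is every $G_t$.
\end{proof}

\begin{cor}\label{interval}
There is a finitely presented non-amenable group $\Gamma$ such that, for every integer $n\geq\T(\Gamma)$, some subgroup $H$ of finite index satisfies $n\leq\T(H)<2n$. In particular, the Tarski number is not a commensurability invariant, and hence not a quasi-isometry invariant, of finitely presented groups.
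\end{cor}
\begin{proof}
Take $p=2$ and $\Gamma=G_1$. Each $G_t/G_{t+1}$ is a finite $2$-group. So we can refine the chain of the $G_t$ to a chain $\Gamma=H_0>H_1>\cdots$ with successive indices $2$. The numbers $\T(H_i)$ are unbounded, by Theorem \ref{main}.

By \cite[Theorem 1(a)]{EGS}, a subgroup $H'$ of finite index in a non-amenable group $H$ satisfies $\T(H')-2\leq[H:H'](\T(H)-2)$. Let $i$ be least with $\T(H_i)\geq n$. If $i=0$, then $\T(H_i)=n$. Otherwise $\T(H_i)\leq2(n-3)+2<2n$.
\end{proof}

\begin{rem}
If $H$ has index $d$ in $G$, a choice of coset representatives identifies $R(G)$ with $M_d(R(H))$. So the rings $R(G_t)$ are all Morita equivalent, and all of them lack UGN, as the Morita invariance proved in \cite{ANP} requires. Theorem \ref{main} shows that this invariance has no uniform quantitative form, even for finitely presented groups: the number of pieces needed to witness $2u\leq u$ is unbounded within one Morita class.

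We have not computed any $\T(G_t)$ exactly, and we do not know precisely which integers are Tarski numbers of finitely presented groups. We also do not know whether an algebra as in Theorem \ref{golod} exists in characteristic zero. Our monoid does not provide one, since no power of the sum of its generators vanishes there. \hfill$\Box$
\end{rem}

\begin{thebibliography}{99}

\bibitem{ANP} G. Abrams, T.\,G. Nam and N.\,T. Phuc, Leavitt path algebras having unbounded generating number, \emph{J. Pure Appl. Algebra}, \textbf{221} (2017), 1322--1343.

\bibitem{CGH} T. Ceccherini-Silberstein, R.\,I. Grigorchuk and P. de la Harpe, Amenability and paradoxical decompositions for pseudogroups and for discrete metric spaces, \emph{Proc. Steklov Inst. Math.}, \textbf{224} (1999), 57--97.

\bibitem{DRS} B. Durand, A. Romashchenko and A. Shen, Fixed-point tile sets and their applications, \emph{J. Comput. System Sci.}, \textbf{78} (2012), 731--764.

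\bibitem{Ele} G. Elek, The $K$-theory of Gromov's translation algebras and the amenability of discrete groups, \emph{Proc. Amer. Math. Soc.}, \textbf{125} (1997), 2551--2553.

\bibitem{EGS} M. Ershov, G. Golan and M. Sapir, The Tarski numbers of groups, \emph{Adv. Math.}, \textbf{284} (2015), 21--53; arXiv:1401.2202.

\bibitem{EJ} M. Ershov and A. Jaikin-Zapirain, Property (T) for noncommutative universal lattices, \emph{Invent. Math.}, \textbf{179} (2010), 303--347.

\bibitem{Gac} P. G\'acs, Reliable computation with cellular automata, \emph{J. Comput. System Sci.}, \textbf{32} (1986), 15--78.

\bibitem{Gol} E.\,S. Golod, On nil-algebras and finitely approximable $p$-groups, \emph{Izv. Akad. Nauk SSSR Ser. Mat.}, \textbf{28} (1964), 273--276.

\bibitem{IK} I. Ivanov-Pogodaev and A. Kanel-Belov, Construction of infinite finitely presented nilsemigroup, arXiv:1412.5221.

\bibitem{vdK} W. van der Kallen, Injective stability for $K_2$, \emph{Ann. Sci. \'Ecole Norm. Sup.} (4), \textbf{9} (1976), 503--515.

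\bibitem{KM} S. Krsti\'c and J. McCool, Presenting $GL_n(k\langle T\rangle)$, \emph{J. Pure Appl. Algebra}, \textbf{141} (1999), 175--183.

\bibitem{LS} T.\,H. Lenagan and A. Smoktunowicz, An infinite dimensional affine nil algebra with finite Gelfand--Kirillov dimension, \emph{J. Amer. Math. Soc.}, \textbf{20} (2007), 989--1001.

\bibitem{LP} H.\,R. Lewis and C.\,H. Papadimitriou, Symmetric space-bounded computation, \emph{Theoret. Comput. Sci.}, \textbf{19} (1982), 161--187.

\bibitem{Lod} Y. Lodha, An upper bound for the Tarski numbers of non amenable groups of piecewise projective homeomorphisms, arXiv:1604.05997.

\bibitem{LM} Y. Lodha and J.\,T. Moore, A nonamenable finitely presented group of piecewise projective homeomorphisms, \emph{Groups Geom. Dyn.}, \textbf{10} (2016), 177--200.

\bibitem{LO} K. Lorensen and J. \"Oinert, Generating numbers of rings graded by amenable and supramenable groups, arXiv:2201.04087.

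\bibitem{Mil} J. Milnor, \emph{Introduction to algebraic $K$-theory}. Ann. of Math. Studies 72, Princeton University Press, 1971.

\bibitem{OS} A.\,Yu. Ol'shanskii and M.\,V. Sapir, Non-amenable finitely presented torsion-by-cyclic groups, \emph{Publ. Math. Inst. Hautes \'Etudes Sci.}, \textbf{96} (2002), 43--169.

\bibitem{OAI} OpenAI, preprints on finitely presented periodic groups and nil algebras, 2026, \texttt{github.com/openai/math}.

\bibitem{Wei} C.\,A. Weibel, Mayer--Vietoris sequences and module structures on $NK_*$, in: \emph{Algebraic $K$-theory, Evanston 1980}, Lecture Notes in Math. 854, Springer, 1981, 466--493.

\end{thebibliography}
\end{document}
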